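\documentclass[12pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\ov{\overline}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Dense geodesics on generic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how much of a closed surface can be filled by one geodesic.
We prove that a $C^\infty$-generic Riemannian metric on any closed surface
has a geodesic whose image is dense.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected surface with a $C^\infty$ Riemannian metric $g$.
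A free particle on $M$ runs along a geodesic. Its position and velocity evolve under the
{\it geodesic flow} $\phi^t$ on the unit tangent bundle $N$, and its path is the image
of an orbit under the projection $\pi:N\to M$.
How much of $M$ one path can fill depends on the metric.
In negative curvature almost every geodesic is dense, while on a sphere of revolution none is.
In this paper we ask what happens for a generic metric, and we show that some
geodesic is dense in $M$.

Dense geodesics are usually obtained from ergodicity, as in the examples on the sphere of
Donnay \cite{Don1} and of Burns and Gerber \cite{BG}.
The known generic results concern infinite families of geodesics.
Irie proved in \cite{Iri} that the union of all closed geodesics is generically dense in $M$.
Li and Staffa \cite{LS} found sequences of closed geodesics whose averages
equidistribute in $M$, see also \cite{LL}.
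Recently Liu and Ures \cite{LU} proved that closed orbits are generically dense in $N$.
In another direction, Xia and Zhang \cite{XZ2} showed that every hyperbolic closed geodesic
on a generic convex sphere has homoclinic orbits, and Contreras and Oliveira \cite{CO}
extended this to all Kupka--Smale surfaces.
None of these results produces one geodesic that visits all parts of $M$.
As far as we know, the generic existence of such a geodesic was open on every closed surface.

There are two obstacles. First, invariant tori divide $N$ into separate regions, and closed
geodesics from different regions can't be shadowed by one orbit.
So we have to find one region that lies over all of $M$.
Second, we have to place homoclinic orbits of that region over any given disk,
by a perturbation which is $C^\infty$-small and which affects all directions over the disk at once.

\begin{thm}\label{main}
Let $M$ be a closed connected surface, orientable or not.
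For a $C^\infty$-generic metric on $M$ the following hold.
\begin{enumerate}
\item There is a hyperbolic closed geodesic whose transverse homoclinic geodesics
have dense union in $M$.
\item There is a geodesic $\gamma$ such that $\gamma([0,\infty))$ is dense in $M$.
Such geodesics start from every point of an open and dense subset of $M$.
\item For every $\epsilon>0$ there is a hyperbolic closed geodesic which is
$\epsilon$-dense in $M$.
\end{enumerate}
\end{thm}
For fixed $\epsilon$ the property in (3) is $C^2$-open.
So (3) is also $C^r$-generic for every $r\ge2$.

Density in $M$ can't be improved to density in $N$.
On every closed surface there is an open set of metrics having an elliptic closed orbit
surrounded by KAM tori, and for these metrics no orbit is dense in $N$.

The two obstacles are removed by the next two propositions. The terms are recalled in \S\ref{pre}.
\begin{pro}\label{stem}
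Let $g$ be a Kupka--Smale metric whose elliptic closed orbits are Moser stable.
Then there is a hyperbolic closed orbit $a$ such that $\pi(W^u(a))$ is dense in $M$.
\end{pro}

\begin{pro}\label{connect}
Let $g$ be a Kupka--Smale metric, $a$ a hyperbolic closed orbit, and $B\subset M$ an open set
that meets $\pi(W^u(a))$. Then there are metrics arbitrarily $C^\infty$-close to $g$
for which $a$ has a transverse homoclinic orbit meeting $\pi^{-1}(B)$.
\end{pro}

Proposition \ref{stem} involves no perturbation. In positive genus it follows from the work of
Morse and Hedlund. On the sphere it comes from the fact that time reversal has no fixed point.
There we use the theory of aperiodic continua of Franks and Le Calvez \cite{FLC},
Koropecki \cite{Kor}, and Koropecki and Nassiri \cite{KN}.
The use of a nonnegative perturbation in Proposition \ref{connect} is modeled on Irie's closing
lemma \cite{Iri}. Instead of a volume formula we use the relation between action and
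the area of a lobe, which is familiar from \cite{MMP}.

\section{Preliminary}\label{pre}

In this section we fix the notation and state the known results that we use.

\subsection{The space of metrics}
Let $\cM$ be the space of $C^\infty$ metrics on $M$ with the $C^\infty$ topology.
It is a Baire space with a countable base. A property is {\it generic} if it holds on a residual
subset of $\cM$. We identify the unit tangent bundles of different metrics by rescaling vectors.
The geodesic flow is the Reeb flow of the Liouville form $\lambda$ on $N$.
The {\it time reversal} $\sigma(v)=-v$ preserves volume, has no fixed point, and satisfies
$\sigma\phi^t=\phi^{-t}\sigma$. A subset of $N$ is {\it invariant} if all the maps $\phi^t$ preserve it.

For a hyperbolic closed orbit $a$, let $W^s(a)$ and $W^u(a)$ be its two-dimensional stable and
unstable manifolds. The components of $W^s(a)\setminus a$ and $W^u(a)\setminus a$ are its
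{\it separatrices}. Two such orbits are {\it homoclinically related} if the unstable manifold of
each one meets the stable manifold of the other transversally somewhere. This relation persists under
perturbation. By the inclination lemma \cite{KH}, the stable manifolds of related orbits have the same closure.
So do their unstable manifolds, and so do their sets of transverse homoclinic points.

\subsection{Some known properties}
A metric is {\it Kupka--Smale} if no closed orbit has a root of unity as a Floquet multiplier,
and all intersections of stable and unstable manifolds are transverse.
An elliptic closed orbit is {\it Moser stable} if it has arbitrarily small neighborhoods
which are invariant solid tori, bounded by tori on which the flow is orbit equivalent to an
irrational linear flow. Let $\cR$ be the set of Kupka--Smale metrics whose elliptic closed orbits are
all Moser stable. By \cite{KT}, \cite[Theorem 2.5]{CP} and Moser's twist theorem,
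$\cR$ is residual in $\cM$.

\begin{thm}[{\cite[Theorem A]{CO}}]\label{co}
For a Kupka--Smale metric, every separatrix of a hyperbolic closed orbit $a$ contains a homoclinic
orbit, and $\ov{W^s(a)}=\ov{W^u(a)}$.
\end{thm}

\begin{thm}[\cite{Mor,Hed}, see also \cite{Ban,Bia}]\label{morse}
Let $M$ be orientable of positive genus. Suppose that a nontrivial primitive free homotopy class contains
only finitely many closed geodesics of least length. Then these geodesics have no conjugate points,
and every point of $M$ is the origin of a geodesic ray asymptotic to one of them.
Moreover, they can be ordered so that consecutive ones are joined by heteroclinic geodesics in both directions.
\end{thm}

\subsection{Birkhoff sections}
By \cite[Theorem A]{CM}, the flow of a Kupka--Smale metric has a {\it Birkhoff section}.
This is a compact connected immersed surface which meets every orbit segment of some fixed length.
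Its boundary covers a finite nonempty union $L$ of closed orbits, and its interior $S$ is embedded in
$N\setminus L$ transversally to the flow.
The return map $f:S\to S$ is a diffeomorphism preserving the area form $\omega=d\lambda|_S$,
and $S$ has finite area. The flow defines a covering $S\times\R\to N\setminus L$, which presents
$N\setminus L$ as the mapping torus of $f$.

Let $U\subset N$ be a connected invariant open set. Then $U\setminus L$ is connected, so $f$ permutes the
components of $U\cap S$ transitively. Hence
\begin{equation}\label{finite}
U\cap S\text{ has finitely many components, all of the same area.}
\end{equation}
The next theorem applies to the powers of $f$, after we compactify each end of $S$ by a point.

\begin{thm}[\cite{Kor}, see also \cite{FLC}]\label{kor}
Let $F$ be an area-preserving homeomorphism of a closed oriented surface, and let $X$ be a proper
invariant continuum without periodic points. Then $X$ is the intersection of a decreasing sequence of
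closed annuli, each essential in the previous one. If $F$ acts trivially on $\check H^1(X;\Z)=\Z$,
then the rotation set of $F|_X$ is a single irrational number.
\end{thm}

\subsection{Graph selectors}
We define Hamiltonian vector fields by $\iota_{X_F}\omega=dF$.
Let $\ell_t$ be the image of the $x$-axis under a Hamiltonian isotopy of $(\R^2,dx\wedge dy)$,
generated by a compactly supported Hamiltonian $P_t$, where $t$ ranges in a compact interval.
Let $A_t:\ell_t\to\R$ be the primitive of $y\,dx$ that vanishes near the left end of $\ell_t$.

\begin{thm}[Chaperon and Sikorav, see \cite{Cha,PPS,Roo}]\label{selector}
There is a Lipschitz function $u(t,x)$ such that, for every $(t,x)$, we have
$u(t,x)=A_t(x,y)$ for some $y$ with $(x,y)\in\ell_t$.
\end{thm}

It follows that for almost every $(t,x)$ there is a point $(x,y)\in\ell_t$ with
\begin{equation}\label{hj}
\partial_xu(t,x)=y,\qquad \partial_tu(t,x)=-P_t(x,y).
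\end{equation}
Indeed, by Sard's theorem almost every $(t,x)$ has a neighborhood over which $\bigcup_t\{t\}\times\ell_t$
consists of finitely many smooth sheets. On each sheet $A_t$ is a smooth function of $(t,x)$ satisfying
\eqref{hj}. Two Lipschitz functions have the same derivative at almost every point where they agree,
so $u$ satisfies \eqref{hj} as well.

\section{Invariant sets and time reversal}

In this section we prove Proposition \ref{stem}. We fix $g\in\cR$ and a Birkhoff section.
The first lemma is a variant of the accumulation lemma of Mather \cite{Mat}.
Like the proofs in \cite{Oli} and \cite[Lemma 3.1]{XZ1}, it rests on a comparison of areas.
Rectangles of the same kind are used in \cite{CO}.

\begin{lem}\label{meet}
Let $U\subset N$ be a connected invariant open set, and let $b\subset\ov U$ be a hyperbolic closed orbit.
Then $U$ meets both $W^s(b)$ and $W^u(b)$.
\end{lem}
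\begin{proof}
Suppose not. By Theorem \ref{co}, $U$ is then disjoint from $W^s(b)\cup W^u(b)$.
Let $D$ be a small transverse disk centered at a point of $b$, meeting $L$ at most at its center.
By Theorem \ref{co} and the inclination lemma, arcs of $W^s(b)\cap D$ converge in the $C^1$ sense to
the local stable arc from both sides. The same is true for the local unstable arc.

Orbits of $U$ pass arbitrarily close to the center, and then leave along the local unstable arc.
So $\ov U$ contains a point $p$ of that arc which is close to the center but different from it.
Take two stable arcs crossing the local unstable arc on either side of $p$, both on the same side of the center.
Together with two unstable arcs close to the local one, they bound a rectangle $R\subset D\setminus L$
with $p$ in its interior. Its boundary misses $U$, and its area can be made arbitrarily small.

Since $R$ is simply connected, it lifts to $S\times\R$. So we can push $R$ along the flow by an
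area-preserving immersion $j:R\to S$. The set $j(R\cap U)$ is nonempty, and it is open because
$U\cap\partial R=\emptyset$. It equals $j(R)\cap U$, so it is also closed in $U\cap S$.
Hence it contains a component of $U\cap S$, whose area is at most $\area(R)$.
For small $R$ this contradicts \eqref{finite}.
\end{proof}

\begin{lem}\label{aper}
If $U$ and $V$ are disjoint connected invariant open sets, then $\ov U\cap\ov V$ contains no closed orbit.
\end{lem}
\begin{proof}
Let $b\subset\ov U\cap\ov V$ be a closed orbit. If $b$ is hyperbolic, then $U$ meets $W^s(b)$ and $V$ meets
$W^u(b)$ by Lemma \ref{meet}. The inclination lemma gives $W^u(b)\subset\ov U$, so $U$ meets $V$.
If $b$ is elliptic, take an invariant solid torus around $b$ that contains neither $U$ nor $V$.
Both sets meet its boundary. The flow there is minimal, so both sets contain the boundary.
In each case we have a contradiction.
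\end{proof}

From now until the proof of Proposition \ref{stem} we assume $M=S^2$, so that $N=\R P^3$.

\begin{lem}\label{torus}
Let $Y\subset N$ be a nonempty compact connected invariant set without closed orbits,
such that $Y\cap S$ has finitely many components.
Then $N\setminus Y$ has exactly two components, and $\sigma Y\neq Y$.
\end{lem}
\begin{proof}
The map $f$ permutes the components of $Y\cap S$ cyclically. Let $X$ be one of them, and let $F$ be the
first power of $f$ that preserves it. Then $Y$ is the mapping torus of $F|_X$.
By Theorem \ref{kor}, $X$ has the \v Cech cohomology of a circle.
The map $F$ acts trivially on $\check H^1(X;\Z)$. Otherwise $F$ would conjugate $F^2$ to itself
while changing the sign of its rotation number, which is irrational.
By the Wang sequence, $\check H^k(Y;\Z)$ equals $\Z,\Z^2,\Z$ for $k=0,1,2$, and vanishes for $k>2$.
Since $N$ is a rational homology sphere, Alexander duality shows that $N\setminus Y$ has two components.

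Now suppose $\sigma Y=Y$. Each invariant probability measure $m$ on $Y$ has an asymptotic cycle
$C_m:\check H^1(Y;\Z)\to\R$, see \cite{Sch}. Choose a basis formed by the class of the fibration of the mapping
torus and a class that restricts to a generator on $X$. In this basis every $C_m$ is a positive multiple of
$(1,\rho)$, where $\rho$ is a fixed real representative of the irrational rotation number of $F|_X$.
Since $\sigma$ reverses the flow, $C_{\sigma_*m}=-C_m\circ\sigma^*$.
So the transpose of the integer involution $\sigma^*$ has eigenvalue $-1$ on a line of irrational slope.
Its eigenspaces are rational, hence $\sigma^*=-\mathrm{Id}$ on $\check H^1(Y;\Z)$.

As $\sigma$ acts freely, there is a spectral sequence \cite[\S IV.9]{Bre}
$$E_2^{i,k}=H^i\big(\Z/2;\check H^k(Y;\Z)\big)\Longrightarrow \check H^{i+k}(Y/\sigma;\Z).$$
For odd $i\ge3$ we have $E_2^{i,1}=(\Z/2)^2$ and $E_2^{i+2,0}=0$, while $E_2^{i-2,2}$ has order at most two.
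The only possible differentials out of and into position $(i,1)$ involve these last two groups.
So $E_\infty^{i,1}\ne0$, and $\check H^{i+1}(Y/\sigma;\Z)\neq0$.
This is impossible, since $Y/\sigma$ is a compact subset of a $3$-manifold.
\end{proof}

We call a connected set $Y\subset N$ a {\it wall} if $Y=\partial U=\partial V$ for two disjoint nonempty
connected invariant open sets $U$ and $V$. We call $U$ and $V$ its {\it sides}.
Note that $\sigma$ maps walls to walls.
Walls are a three-dimensional version of the frontiers in \cite{FLC,KN}.

\begin{lem}\label{wall}
\begin{enumerate}
\item Every wall $Y$ satisfies the hypotheses of Lemma \ref{torus}.
In particular, $N\setminus Y$ is the union of its two sides.
\item Two walls are equal or disjoint. In particular, $Y\cap\sigma Y=\emptyset$.
\item Let $V$ be a nonempty connected invariant open set, and let $U$ be a component of $N\setminus\ov V$.
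Then $\partial U$ is a wall contained in $\ov V$. One of its sides is $U$, and the other contains $V$.
\end{enumerate}
\end{lem}
\begin{proof}
(1). By Lemma \ref{aper}, $Y$ contains no closed orbit. So $Y\cap S$ is compact.
Suppose that it splits into $n$ disjoint nonempty compact sets, and surround them by disjoint open sets
$A_1,\dots,A_n\subset S$. Cover $S$ by $A=\bigcup A_i$ and $A'=S\setminus Y$.
Consider the graph whose vertices are the components of $A$ and of $A'$, and whose edges are the components
of $A\cap A'$. By the Mayer--Vietoris sequence, its first Betti number is at most $b_1(S)$.

Let $U,V$ be the sides of $Y$. The components of $U\cap S$ and $V\cap S$ are components of $A'$,
and by \eqref{finite} there are finitely many of them, say $m$.
Each $A_i$ has a component that meets $Y$, and this component meets both $U\cap S$ and $V\cap S$.
So the graph has a subgraph with at most $n+m$ vertices and $2n$ edges. Hence $n\le m+b_1(S)$.

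(2). If two walls $Y$ and $Y'$ meet, then Lemma \ref{torus} applies to $Y\cup Y'$.
Let $U_1,U_2$ be the components of its complement. Walls have empty interior,
so each side of $Y$ contains one $U_i$ as a dense subset. Thus $Y=\ov{U_1}\cap\ov{U_2}$,
and the same holds for $Y'$.

(3). Let $U'$ be the component of $N\setminus\ov U$ containing $V$.
Then $\partial U'\subset\partial U\subset\ov V\subset\ov{U'}$. Since $\partial U$ misses $U'$,
we get $\partial U=\partial U'$. The closed sets $\ov U$ and $N\setminus U$ are connected and cover $N$.
Since $H^1(N;\Z)=0$, their intersection $\partial U$ is connected.
\end{proof}

The {\it small side} $U_Y$ of a wall $Y$ is the side that does not contain $\sigma Y$.
Clearly $U_{\sigma Y}=\sigma U_Y$.

\begin{lem}\label{small}
\begin{enumerate}
\item $U_Y\cap\sigma U_Y=\emptyset$.
\item Two small sides are nested or have disjoint closures.
\item Every elliptic closed orbit lies in a small side.
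\end{enumerate}
\end{lem}
\begin{proof}
Let $Y\neq Y'$ be walls, and let $U$ be the side of $Y$ not containing $Y'$.
Then $\ov U$ is connected and misses $Y'$. So
\begin{equation}\label{side}
\ov U\text{ lies in the side of $Y'$ that contains }Y.
\end{equation}
Taking $Y'=\sigma Y$ gives (1).

Statement (2) follows from \eqref{side} unless $Y'\subset U_Y$ and $Y\subset U_{Y'}$.
In that case \eqref{side} shows that the other side of $Y$ lies in $U_{Y'}$. So $\sigma U_Y\subset U_{Y'}$ by (1).
Similarly $\sigma U_{Y'}\subset U_Y$. Then $U_{Y'}=\sigma U_Y$ and $Y'=\sigma Y$,
which contradicts $Y'\subset U_Y$.

For (3), the boundary of a thin invariant solid torus around the orbit is a wall.
By (1), a small side has at most half of the total volume. So the small side is the open solid torus.
\end{proof}

\begin{pro}\label{outside}
Some closed orbit lies in no small side.
\end{pro}
\begin{proof}
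Let $Z$ be the complement of the union of all small sides. It is compact and invariant, and $\sigma Z=Z$.
Suppose that $Z$ contains no closed orbit. We will check the other hypotheses of Lemma \ref{torus} for $Z$,
and this gives a contradiction.

First we find a wall inside $Z$. Fix a closed orbit, and let $V$ be the union of the small sides containing it.
These form a chain, so $V$ is connected and $V\cap\sigma V=\emptyset$.
By Lemma \ref{wall}-(3) there is a wall $Y_0\subset\partial V$.
A small side that meets $Y_0$ would meet $V$. It would then lie in $V$ by Lemma \ref{small}-(2),
which is impossible. So $Y_0\subset Z$. Let $n_0$ be the number of components of $Y_0\cap S$.

Let $\cF$ be a finite family of small sides that covers $L$, and let $Z_\cF$ be the complement of their union.
The maximal members $U_{Y_1},\dots,U_{Y_m}$ of $\cF$ have disjoint closures, so $Y_i\subset Z_\cF$.
The set $Z_\cF$ is connected. Otherwise we could split it into two closed sets, attach each $U_{Y_i}$ to the
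one containing $Y_i$, and disconnect $N$.

Each component of $Z_\cF\cap S$ meets the boundary of this set in $S$.
Hence it contains a component of some $Y_i\cap S$, with $1\le i\le m$.
So $Z_\cF\cap S$ has finitely many components, and $f$ permutes them transitively.
Therefore each of them contains a component of $Y_0\cap S$, and there are at most $n_0$ of them.

Finally, $Z$ is the intersection of the directed family of compact sets $Z_\cF$.
So $Z$ is connected, and $Z\cap S$ has at most $n_0$ components.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stem}]
The hypotheses lift to the orientation cover, and the conclusion descends from it.
So we may assume that $M$ is orientable.

\noindent{\bf Case 1.} $M$ has positive genus. Fix a nontrivial primitive free homotopy class.
By nondegeneracy it contains finitely many shortest closed geodesics.
They are hyperbolic, since they are nondegenerate and have no conjugate points.
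By Theorem \ref{morse} they are homoclinically related, and the projections of their stable manifolds cover $M$.
So any one of them has the required property, by Theorem \ref{co}.

\noindent{\bf Case 2.} $M=S^2$. Let $a$ be given by Proposition \ref{outside}.
It is hyperbolic by Lemma \ref{small}-(3). Let $B\subset M$ be an open disk, and put
$V=\bigcup_t\phi^t(\pi^{-1}B)$. This is a connected invariant open set with $\sigma V=V$.
If $a$ misses $\ov V$, then Lemma \ref{wall}-(3) gives a wall with $a$ on one side and $V$ on the other.
The side containing $V$ is not small, by Lemma \ref{small}-(1). So $a$ lies in a small side, a contradiction.
Hence $a\subset\ov V$. By Lemma \ref{meet}, $W^u(a)$ meets $V$, and therefore it meets $\pi^{-1}(B)$.
\end{proof}

\section{Positive deformations and homoclinic points}

In this section $(S,\omega)$ is the interior of a compact connected surface, with an area form of finite total area.
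The first lemma bounds the amount of area that can flow across a thin lobe.

\begin{lem}\label{flux}
Let $\Delta\subset S$ be a closed disk bounded by two smooth arcs $\alpha$ and $\beta$ that meet transversally
at their endpoints. Let $\Psi_t$, $0\le t\le1$, be the Hamiltonian isotopy generated by $-G_t$, where
$G_t$ is compactly supported and vanishes on a fixed neighborhood of $\alpha$.
Let $\tau$ be a smooth arc that leaves an interior point of $\alpha$ transversally into $\Delta$,
does not meet $\alpha$ again, and ends at a point $z$. Suppose that for every $t$,
$$z\notin\Psi_t(\Delta)\qquad\text{and}\qquad G_t\ge c\ \text{ on }\tau\cap\Psi_t(\beta).$$
Then $\area(\Delta)\ge c$.
\end{lem}
\begin{proof}
We first move the picture to the plane. Extend $\alpha$ slightly at both ends to a compact arc $\alpha'$.
If the extension is short, then $\Psi_t(\Delta)\cap\alpha'=\alpha$ for all $t$, and $\tau$ meets $\alpha'$
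only at its initial point. Remove $\alpha'$ and $z$ from $S$, and put back the interior of $\alpha'$ as a boundary
line, on the side of $\Delta$. Take the universal cover of this surface and keep only one of its boundary lines.
We get a surface $\Pi$ diffeomorphic to a closed half-plane.
The disks $\Psi_t(\Delta)$ lift to disks in $\Pi$ with a common base on $\partial\Pi$.
The arc $\tau\setminus\{z\}$ lifts to a properly embedded ray issuing from this base.

Choose oriented coordinates $(x,s)\in\R\times[0,\infty)$ on $\Pi$ in which the ray is $\{x=0\}$.
Write $\omega=\varrho\,dx\wedge ds$, and put $y=\int_0^s\varrho(x,s')\,ds'$.
Then $(x,y)$ embeds $\Pi$ in $\{y\ge0\}$ with $\omega=dx\wedge dy$.
The base becomes an interval $[x_-,x_+]$ of the $x$-axis, with $x_-<0<x_+$.

Fix $\eta>0$. Let $\ell_t$ be the $x$-axis with $[x_-,x_+]$ replaced by the lift of $\Psi_t(\beta)$.
Round off its two corners inside $\{y\ge0\}$, independently of $t$, in the region where $G_t$ vanishes.
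Then $I=\int_{\ell_t}y\,dx$ does not depend on $t$, and we can arrange that $I\le\area(\Delta)+\eta$.

Extend the family $\ell_t$ smoothly to $-1\le t\le0$ by a compactly supported isotopy of embedded lines,
with $\ell_{-1}$ the $x$-axis. Choose $x_0>0$ so that all these lines agree with the axis over $[x_0-1,\infty)$.
Over $[x_0,x_0+1]$, replace the axis by the graph of a multiple of a bump function,
so that $\int_{\ell_t}y\,dx=0$ for every $t$.
The new family is induced by a compactly supported Hamiltonian isotopy.
For $0\le t\le1$ its Hamiltonian equals $-G_t$ on the lift of $\Psi_t(\beta)$.

Let $u$ be given by Theorem \ref{selector}, and consider $0\le t\le1$ and $x\le x_0$.
We have $u(t,x)=0$ for $x$ very negative, and $u(t,x_0)=I$.
By \eqref{hj}, $\partial_xu\ge0$ almost everywhere. So $0\le u\le I$.
On the other hand, by compactness there is $\delta>0$ such that every point of $\ell_t$ with $|x|<\delta$
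lies on the lift of $\Psi_t(\beta)$ and satisfies $G_t\ge c-\eta$.
By \eqref{hj} again, $u(1,x)-u(0,x)\ge c-\eta$ for almost every such $x$.
Hence $c-\eta\le I\le\area(\Delta)+\eta$, and $\eta$ was arbitrary.
\end{proof}

Now let $f$ be a diffeomorphism of $S$ preserving $\omega$, and let $\cO$ be a hyperbolic periodic orbit
whose invariant manifolds $W^s$ and $W^u$ are transverse.
By a {\it trellis} we mean a finite union of compact arcs of $W^s$ and $W^u$ which contains $\cO$,
and each of whose components meets $\cO$. It is a finite graph.
The components of its complement are its {\it cells}.

\begin{lem}\label{thin}
For every $c>0$ there is a trellis $T_0$, containing a neighborhood of $\cO$ in $W^s$,
with the following property. Let $k\in\Z$, and let $\alpha\subset W^u$ be a compact arc that meets
$f^{-k}(T_0)$ exactly at its endpoints. Then $\alpha$ separates a cell of $f^{-k}(T_0)$,
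and one of the two pieces is a disk of area less than $c$.
\end{lem}
\begin{proof}
For a trellis $T$, summing over its cells $C$, put
$$\Phi(T)=\sum_C\area(C)^2+\sum_{b_1(C)>0}\area(C)+\sum_Cb_1(C)^2 .$$
The disks are the cells with $b_1(C)=0$. Clearly $\Phi(f(T))=\Phi(T)$.

A larger trellis is obtained from $T$ by attaching arcs one at a time, at one end or at both ends.
The first operation does not change $\Phi$. The second cuts a cell $C$ along a properly embedded line,
and it increases none of the three sums. If the cut does not separate $C$, then $b_1(C)$ drops by one.
If it separates $C$ into $C_1$ and $C_2$, then $b_1(C)=b_1(C_1)+b_1(C_2)$.
Suppose that the cut does not separate off a disk of area less than $c$. There are three possibilities.
\begin{itemize}
\item The cut does not separate, or neither $C_i$ is a disk. The third sum drops by at least $1$.
\item Exactly one $C_i$ is a disk. The second sum drops by at least $c$.
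\item Both $C_i$ are disks. The first sum drops by at least $2c^2$.
\end{itemize}
So it suffices to choose $T_0$ with $\Phi(T_0)<\inf\Phi+\min\{1,c,2c^2\}$, and to enlarge it
so that it contains a neighborhood of $\cO$ in $W^s$.
\end{proof}

Let $\Lambda\subset S\setminus\cO$ be compact. A {\it positive deformation} of $f$ supported in $\Lambda$
is a smooth family of diffeomorphisms $f_t$, $0\le t\le1$, with
$$f_0=f,\qquad \partial_tf_t=Df_t\cdot X_{F_t},\qquad F_t\ge0,\qquad \supp F_t\subset\Lambda.$$
In particular $f_t=f$ outside $\Lambda$.

\begin{pro}\label{create}
Let $\alpha\subset W^u\setminus\cO$ be a compact arc with homoclinic endpoints, and let $\alpha_0\subset\alpha$
be an open subarc without homoclinic points. Suppose that for each of the two sides of $\alpha$ we are given
a positive deformation $f_t$ supported in $\Lambda$, and a smooth arc $\tau$, such that
\begin{enumerate}
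\item $f^{-j}(\alpha)\cap\Lambda=\emptyset$ for all $j\ge1$;
\item $\tau$ leaves a point of $\alpha_0$ transversally on the given side, and does not meet $\alpha$ again;
\item $\tau$ ends at a point $z\in W^s$, and $f_t^n(z)=f^n(z)$ for all $t$ and all large $n$;
\item $F_t>0$ on $\tau$ for all $t$.
\end{enumerate}
Then for one of the two deformations and some $t$, the orbit $\cO$ has a homoclinic orbit of $f_t$
that meets $\Lambda$.
\end{pro}
\begin{proof}
Suppose not. Choose $c>0$ such that $F_t\ge c$ on $\tau$, for all $t$ and for both deformations.
Let $T_0$ be given by Lemma \ref{thin}. Write $T=f^{-k}(T_0)=T^s\cup T^u$, where $T^s$ and $T^u$ are the unions
of its stable and unstable arcs. Take $k$ so large that $T^s$ contains the endpoints of $\alpha$ and both points $z$,
that $T^u$ misses $\alpha$, and that $T^u$ and all its backward iterates miss both sets $\Lambda$.

Let $\alpha^*$ be the closure of the component of $\alpha\setminus T$ containing $\alpha_0$.
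By Lemma \ref{thin} it cuts off a disk $E$ of area less than $c$ from a cell of $T$.
This disk lies on one side of $\alpha^*$. From now on we use the deformation and the arc $\tau$
that belong to this side.

Fix $n$ so large that (3) applies and that the forward iterates of $f^n(T^s)$, including $f^n(T^s)$ itself, miss $\Lambda$.
Put $\psi_t=f_t^{-n}\circ f^n$. Then $\psi_t(T^s)$ lies in the stable manifold of $\cO$ for $f_t$,
and $\psi_t(z)=z$. By the chain rule, $\psi_t$ is generated by $-\widetilde G_t$, where
$$\widetilde G_t=\sum_{j=0}^{n-1}F_t\circ f_t^{\,j}\ \ge\ F_t .$$
By (1) and the choice of $k$, the set $\alpha\cup T^u$ lies in the unstable manifold of $\cO$ for every $f_t$.

Let $w\in\psi_t(T^s)\cap(\alpha\cup T^u)$. Either $w\in\cO$ or $w$ is homoclinic for $f_t$.
In both cases its $f_t$-orbit misses $\Lambda$. So near $w$ we have $\psi_{t'}=\mathrm{Id}$ and
$\widetilde G_{t'}=0$ for all $t'$. Hence $\psi_t(T^s)\cap(\alpha\cup T^u)$ is a finite set independent of $t$,
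and all the functions $\widetilde G_t$ vanish on an open neighborhood $\mathcal N$ of it.

The compact sets $\bigcup_t\psi_t(T^s)$ and $(\alpha\cup T^u)\setminus\mathcal N$ are disjoint.
Let $\chi$ be a smooth function equal to $1$ near the first and to $0$ near the second.
Put $G_t=\chi\widetilde G_t$, and let $\Psi_t$ be generated by $-G_t$.
Then $G_t$ vanishes near $\alpha\cup T^u$, and $\Psi_t=\psi_t$ on $T^s$.
In particular $z\in\Psi_t(T)$. Note that $\tau\subset\Lambda$ by (4), so $\tau$ misses $T^u$.
By compactness, $T$ has an open neighborhood $\mathcal W$ such that $\chi=1$ on
$\tau\cap\Psi_t(\mathcal W)$ for all $t$. On this set $G_t\ge F_t\ge c$.

The disk $E$ is relatively compact in $S$. Otherwise it would contain a neighborhood of an end of $S$.
A loop around this end would bound a disk in $E$, and then $E$ would be all of $S$.
So the union of $E$ and the interior of $\alpha^*$ is a closed half-plane, in which the complement
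of $\mathcal W$ is compact. Let $\Delta$ be a half-disk in this half-plane, so large that its base contains the
initial point of $\tau$ in its interior and its other boundary arc $\beta$ lies in $\mathcal W$.
Since $\Delta\cap T=\emptyset$, we have $z\notin\Psi_t(\Delta)$ for all $t$.
Now Lemma \ref{flux} gives $c\le\area(\Delta)\le\area(E)<c$, a contradiction.
\end{proof}

\section{Dense geodesics for generic metrics}

\subsection{Conformal perturbations}
Let $g$ be a Kupka--Smale metric with a fixed Birkhoff section.
Let $H\ge0$ be a smooth function on $M$ whose support misses $\pi(L)$. We also write $H$ for $H\circ\pi$.
The geodesic flow of $g_t=(1+tH)^2g$ is the Reeb flow of $\lambda_t=(1+tH)\lambda$.
It differs from the original flow only on a compact subset of $N\setminus L$.
So for $0\le t\le\delta$, with $\delta$ small, $S$ is still transverse to the flow, and there is a return map
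$\tilde f_t:S\to S$. It preserves $d\lambda_t|_S$.

To keep the area form fixed, define a vector field $\zeta_t$ on $S$ by $\iota_{\zeta_t}d\lambda_t=-H\lambda$,
and let $\mu_t$ be the isotopy that it generates. The field $\zeta_t$ vanishes where $H=0$.
Evaluating the equation on $\zeta_t$ gives $\lambda_t(\zeta_t)=0$, and Cartan's formula gives
$\mu_t^*\lambda_t=\lambda$ on $S$. Put $f_t=\mu_t^{-1}\tilde f_t\mu_t$, and let $c_t(w)$ be the orbit segment
of the perturbed flow from $\mu_t(w)$ to its first return.

Let $\Lambda$ be the set of points $w\in S$ such that the closed segment $c_0(w)$ meets $\pi^{-1}(\supp H)$.
It is compact.

\begin{lem}\label{generator}
We have $\partial_tf_t=Df_t\cdot X_{F_t}$, where $F_t(w)=\int_{c_t(w)}H\lambda\ge0$ and $\supp F_t\subset\Lambda$.
If $w\in\Lambda$, then $c_t(w)$ meets $\pi^{-1}(\supp H)$.
\end{lem}
\begin{proof}
Write $\partial_tf_t=Df_t\cdot X_t$ and $\vartheta_t(w)=\int_{c_t(w)}\lambda_t$.
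As $\vartheta_t$ is the return time, $f_t^*\lambda-\lambda=d\vartheta_t$.
Differentiating in $t$, we get
$$\iota_{X_t}\omega=d\big(\partial_t\vartheta_t-(f_t^*\lambda)(X_t)\big).$$
The segment $c_t(w)$ is tangent to $\ker d\lambda_t$. Its endpoints are $\mu_t(w)$ and $\mu_t(f_t(w))$,
and $\lambda_t(\zeta_t)=0$. So the first variation formula gives
$$\partial_t\vartheta_t=\int_{c_t}H\lambda+(f_t^*\lambda)(X_t),$$
and hence $X_t=X_{F_t}$. Finally, if $w\notin\pi^{-1}(\supp H)$, then $\mu_t(w)=w$, and
$c_t(w)$ agrees with $c_0(w)$ until it enters $\pi^{-1}(\supp H)$. If $w$ lies in this set, so does $\mu_t(w)$.
This gives the two claims about $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{connect}]
By Theorem \ref{co} and the Birkhoff--Smale theorem, infinitely many closed orbits are homoclinically related to $a$.
It is enough to prove the proposition for any one of them, so we may assume $a\not\subset L$.
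Some orbit of $W^u(a)\setminus a$ passes over $B$, and no segment of its geodesic lies in $\pi(a\cup L)$.
So after shrinking $B$ we may also assume $\ov B\cap\pi(a\cup L)=\emptyset$.

\smallskip
\noindent{\bf Step 1.} We show that there are metrics arbitrarily close to $g$, and equal to $g$ outside $B$,
for which some homoclinic orbit of $a$ passes over $B$. We may assume that $g$ itself has no such orbit.

Put $\cO=a\cap S$. Let $\Lambda_B$ be the open set of points $w\in S$ such that the closed orbit segment from
$w$ to $f(w)$ passes over $B$. It contains no homoclinic point, and its closure misses $\cO$.
Take an unstable separatrix that passes over $B$. In the corresponding branch of the unstable manifold of $\cO$,
take a fundamental arc $\alpha'$ with homoclinic endpoints.
Some iterate $f^j(\alpha')$ meets $\Lambda_B$, and none does for $j$ very negative.
Let $\alpha$ be the first iterate that meets $\Lambda_B$.

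Take $w_0\in\alpha\cap\Lambda_B$, and a short open arc $\alpha_0\subset\alpha\cap\Lambda_B$ around $w_0$.
Choose a vector $v$ over $B$ on the orbit segment strictly between $w_0$ and $f(w_0)$, at which the unstable
Jacobi field does not vanish. For vectors near $v$, let $r$ denote the last intersection of the orbit with $S$.
Near $v$, the surface $W=r^{-1}(\alpha_0)\subset W^u(a)$ is transverse to the fibers of $\pi$.
By Theorem \ref{co} and the inclination lemma, $W^u(a)$ accumulates on $v$ from both sides of $W$.
Since $W^u(a)\subset\ov{W^s(a)}$, so does $W^s(a)$.

Fix one side. Choose $v'\in W^s(a)$ close to $v$ on this side, and put $z=r(v')$.
The forward geodesic of $z$ is not closed, and it converges to $\pi(a)$. So it has only finitely many
self-intersections in $\ov B$. Moving $v'$ along its orbit, we may assume that this geodesic passes through
$q=\pi(v')$ only once. Let $\tau$ be the image under $r$ of the short arc in the fiber over $q$
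that joins $W$ to $v'$.

Take a small metric ball in $B$ centered at $q$, which does not contain $\pi(z)$ and which meets the forward geodesic of
$z$ in a single diameter. Let $H\ge0$ be a smooth function of the distance to $q$, supported in this ball,
with $H(q)>0$. Let $f_t$ and $\Lambda$ be as in Lemma \ref{generator}.

We check the hypotheses of Proposition \ref{create}. Condition (1) holds because $\Lambda\subset\Lambda_B$,
and (2) holds by construction. The diameters of the ball are unparametrized geodesics of every $g_t$.
So the forward orbit of $z$ is the same curve in $N$ for all $t$. Also $\mu_t$ fixes $z$, and it fixes $f^n(z)$ for large $n$.
This gives (3). For $w\in\tau$ the segment $c_0(w)$ passes over $q$, so $F_0>0$ on $\tau$.
Hence (4) holds for $0\le t\le\delta$, with $\delta$ as small as we wish.

We carry this out on both sides and rescale the parameter.
Proposition \ref{create} and Lemma \ref{generator} then give a metric $g_t$, with $t\le\delta$,
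for which $a$ has a homoclinic orbit passing over $\supp H\subset B$.

\smallskip
\noindent{\bf Step 2.} If this orbit is not transverse, we change the curvature along it as in \cite{Don2}.
In that case the stable and unstable normal Jacobi fields along the homoclinic geodesic are the same field $J$.
Choose a short segment of the geodesic in $B$ which is not met by the rest of the geodesic,
and on which $J\ne0$. In Fermi coordinates $(s,y)$ near this segment, multiply the metric by $e^{2h}$.
Here $h=\epsilon\kappa(s)y^2$ near $y=0$, the function $\kappa\ge0$ is a bump function,
and $h$ is cut off away from $y=0$.
The geodesic is unchanged, and the curvature along it decreases by $2\epsilon\kappa$.
So the Wronskian of the new unstable and stable Jacobi fields is
$\pm2\epsilon\int\kappa J^2\,ds+O(\epsilon^2)$. For small $\epsilon>0$ it is not zero,
and the homoclinic orbit is transverse.
\end{proof}

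\subsection{Homoclinic orbits and dense geodesics}

\begin{proof}[Proof of Theorem \ref{main}]
(1). Let $B_1,B_2,\dots$ be a countable base of nonempty open sets of $M$.
Choose countably many open sets $\cU_j\subset\cM$, each with a continuous family $a_j(g)$, $g\in\cU_j$,
of hyperbolic closed orbits, such that every hyperbolic closed orbit of every metric occurs in some family.
Let $\cA_{ij}$ be the set of $g\in\cU_j$ for which $W^u(a_j(g))$ meets $\pi^{-1}(B_i)$.
Let $\cH_{ij}\subset\cA_{ij}$ be the set for which a transverse homoclinic orbit of $a_j(g)$ meets $\pi^{-1}(B_i)$.
Both sets are open. Kupka--Smale metrics are dense, so $\cH_{ij}$ is dense in $\cA_{ij}$ by
Proposition \ref{connect}. Therefore
$$\cR\setminus\bigcup_{i,j}(\cA_{ij}\setminus\cH_{ij})$$
is residual. For a metric in this set, let $a$ be given by Proposition \ref{stem}.
Then $a$ has a transverse homoclinic orbit passing over each $B_i$. We fix this metric and this orbit.

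(2). The stable Jacobi field has isolated zeros along each geodesic of $W^s(a)$.
So the points $q$ whose fiber meets $W^s(a)$ transversally somewhere form an open and dense subset of $M$.
For such a $q$, let $I_0$ be a compact arc of the fiber which meets $W^s(a)$ transversally at an interior point.

Suppose that $I_{i-1}$ has been chosen with the same property. By the inclination lemma, the surface swept out by
$I_{i-1}$ in forward time accumulates in the $C^1$ sense on every compact part of $W^u(a)$.
Near a transverse homoclinic point over $B_i$, this surface meets $W^s(a)$ transversally.
So there is a compact subarc $I_i\subset I_{i-1}$ which meets $W^s(a)$ transversally at an interior point,
and such that the forward orbit of each of its points passes over $B_i$.
Any vector in $\bigcap_iI_i$ defines a geodesic ray from $q$ that meets every $B_i$.

(3). Choose finitely many transverse homoclinic orbits of $a$ whose projections have $\epsilon/2$-dense union.
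Together with $a$ they form a hyperbolic set. The shadowing lemma \cite{KH} gives a hyperbolic closed orbit that follows
each of them in turn, as long and as closely as we wish. Its projection is $\epsilon$-dense.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori},
Dynamics Reported \textbf{1} (1988), 1--56.

\bibitem{Bia} M. Bialy, \emph{Integrable geodesic flows on surfaces},
Geom. Funct. Anal. \textbf{20} (2010), 357--367.

\bibitem{Bre} G. Bredon, \emph{Sheaf theory}, 2nd ed., Springer, 1997.

\bibitem{BG} K. Burns and M. Gerber, \emph{Real analytic Bernoulli geodesic flows on $S^2$},
Ergodic Theory Dynam. Systems \textbf{9} (1989), 27--45.

\bibitem{Cha} M. Chaperon, \emph{Lois de conservation et g\'eom\'etrie symplectique},
C. R. Acad. Sci. Paris \textbf{312} (1991), 345--348.

\bibitem{CM} G. Contreras and M. Mazzucchelli, \emph{Existence of Birkhoff sections for Kupka--Smale Reeb flows
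of closed contact 3-manifolds}, Geom. Funct. Anal. \textbf{32} (2022), 951--979.

\bibitem{CO} G. Contreras and F. Oliveira, \emph{Homoclinic orbits for geodesic flows of surfaces},
arXiv:2205.14848.

\bibitem{CP} G. Contreras and G. Paternain, \emph{Genericity of geodesic flows with positive topological entropy
on $S^2$}, J. Differential Geom. \textbf{61} (2002), 1--49.

\bibitem{Don1} V. Donnay, \emph{Geodesic flow on the two-sphere. II. Ergodicity},
Lecture Notes in Math. \textbf{1342}, Springer, 1988, 112--153.

\bibitem{Don2} V. Donnay, \emph{Transverse homoclinic connections for geodesic flows},
IMA Vol. Math. Appl. \textbf{63}, Springer, 1995, 115--125.

\bibitem{FLC} J. Franks and P. Le Calvez, \emph{Regions of instability for non-twist maps},
Ergodic Theory Dynam. Systems \textbf{23} (2003), 111--148.

\bibitem{Hed} G. Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients},
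Ann. of Math. \textbf{33} (1932), 719--739.

\bibitem{Iri} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants},
J. Mod. Dyn. \textbf{9} (2015), 357--363.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems},
Cambridge Univ. Press, 1995.

\bibitem{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows},
Math. Ann. \textbf{197} (1972), 323--334.

\bibitem{Kor} A. Koropecki, \emph{Aperiodic invariant continua for surface homeomorphisms},
Math. Z. \textbf{266} (2010), 229--236.

\bibitem{KN} A. Koropecki and M. Nassiri, \emph{Transitivity of generic semigroups of area-preserving surface
diffeomorphisms}, Math. Z. \textbf{266} (2010), 707--718.

\bibitem{LS} X. Li and B. Staffa, \emph{On the equidistribution of closed geodesics and geodesic nets},
Trans. Amer. Math. Soc. \textbf{376} (2023), 8825--8855.

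\bibitem{LL} H. Liu and L. Liu, \emph{Equidistributed closed geodesics on closed Finsler and Riemannian surfaces},
arXiv:2206.15152.

\bibitem{LU} X. Liu and R. Ures, \emph{A smooth closing lemma for geodesic flows on closed surfaces},
arXiv:2612.39613.

\bibitem{MMP} R. MacKay, J. Meiss and I. Percival, \emph{Transport in Hamiltonian systems},
Phys. D \textbf{13} (1984), 55--81.

\bibitem{Mat} J. Mather, \emph{Invariant subsets for area preserving homeomorphisms of surfaces},
Adv. Math. Suppl. Stud. \textbf{7B} (1981), 531--562.

\bibitem{Mor} M. Morse, \emph{A fundamental class of geodesics on any closed surface of genus greater than one},
Trans. Amer. Math. Soc. \textbf{26} (1924), 25--60.

\bibitem{Oli} F. Oliveira, \emph{On the generic existence of homoclinic points},
Ergodic Theory Dynam. Systems \textbf{7} (1987), 567--595.

\bibitem{PPS} G. Paternain, L. Polterovich and K. Siburg, \emph{Boundary rigidity for Lagrangian submanifolds,
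non-removable intersections, and Aubry--Mather theory}, Mosc. Math. J. \textbf{3} (2003), 593--619.

\bibitem{Roo} V. Roos, \emph{Variational and viscosity operators for the evolutive Hamilton--Jacobi equation},
arXiv:1801.09889.

\bibitem{Sch} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. \textbf{66} (1957), 270--284.

\bibitem{XZ1} Z. Xia and P. Zhang, \emph{Homoclinic points for convex billiards},
Nonlinearity \textbf{27} (2014), 1181--1192.

\bibitem{XZ2} Z. Xia and P. Zhang, \emph{Homoclinic intersections for geodesic flows on convex spheres},
arXiv:1601.07079.

\end{thebibliography}

\end{document}
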